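\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\msb}{\mathrm{msb}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rd}[2]{\lfloor #1\rfloor_{#2}}

\title{Pseudorandom Functions in Constant Depth from LPN and LWE\\
(Or: How Shallow Can a Generic PRF Construction Be?)}
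\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ding, Jain, and Komargodski recently showed that weak pseudorandom functions (PRFs) in $\NC^1$ imply strong PRFs in $\NC^1$, and deduced $\NC^1$ PRFs from LPN and LWE. We reduce the depth to a constant. We construct polynomially secure strong PRFs:
\begin{itemize}
\item in $\AC^0[2]$, from \textbf{LPN} with noise rate $n^{-\epsilon}$, for any $\epsilon>0$;
\item in $\TC^0$, from \textbf{LWE} with modulus-to-noise ratio $n^{\epsilon}$, for any $\epsilon>0$;
\item in $\AC^0[2]$, from \textbf{any polynomial-stretch pseudorandom generator (PRG) in $\NC^0$}.
\end{itemize}
The first two come from a constant-depth transformation for weak PRFs that are nearly linear in the key. The third comes from weakening the hypothesis of the earlier generic theorem to a necessary and sufficient condition on PRGs.

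We also show that fully black-box constructions cannot do without such structure. They need $\omega(1)$ rounds of calls to an arbitrary weak PRF, and $\omega(\log\lambda)$ rounds of calls to an arbitrary length-doubling PRG. Both bounds are tight, and the second shows that the GGM construction with Levin's hashing is optimal.
\end{abstract}

\section{Introduction}

A pseudorandom function family (PRF)~\cite{GGM86} is a keyed function that no efficient algorithm can tell from a random function by querying it. In a \emph{weak} PRF (WPRF), this is required only for uniformly random queries. The least circuit depth at which PRFs exist governs their parallel cost, and it also determines which circuit classes are hard to learn with membership queries.

\paragraph{Logarithmic depth.}
Ding, Jain, and Komargodski~\cite{DJK26a} proved that a WPRF of bounded fan-in depth $d(\lambda)$ yields a PRF of depth $O(d(\lambda))$, whenever $d(\lambda)/\log\lambda$ is positive and non-decreasing. A synthesizer~\cite{NR99} can replace the WPRF. They deduced $\NC^1$ PRFs from Learning Parity with Noise (LPN), from Learning With Errors (LWE) with polynomial modulus, and from the Computational Diffie--Hellman (CDH) assumption. Their construction is a GGM tree whose state shrinks from level to level, an idea they call \emph{tapering}.

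\paragraph{Constant depth?}
That tree has a superconstant number of dependent levels, so it gives no constant-depth circuit, even from a constant-depth WPRF. PRFs in $\TC^0$ are known from DDH and factoring~\cite{NR04}, from Ring-LWE with superpolynomial modulus~\cite{BPR12}, and from an assumption on expander-based functions~\cite{AR16}. In the smaller class $\AC^0[2]$ there is a recent candidate~\cite{BDE26}, but we know of no earlier construction from a standard assumption. There are no PRFs in $\AC^0$~\cite{LMN93}.

\paragraph{Weaker starting points?}
One would also like to start from a low-depth pseudorandom generator (PRG). As explained in~\cite{DJK26a}, the direct implementation of GGM misses $\NC^1$ even for a PRG of constant depth, because every level must select one of many output blocks.

\subsection{Our Contributions}

\paragraph{WPRFs $\Longrightarrow$ PRFs in constant depth.}
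Call a WPRF \emph{nearly linear} if its output differs from a linear form in the key by $n^{-\epsilon}$ on average, relative to the modulus (Definition~\ref{def:nl}).

\begin{theorem}[See Section~\ref{sec:generic}]\label{thm:linear}
A nearly linear WPRF in $\TC^0$ implies a PRF in $\TC^0$. A nearly linear WPRF with modulus $2$ in $\AC^0[2]$ implies a PRF in $\AC^0[2]$.
\end{theorem}

\paragraph{A necessary and sufficient hypothesis.}
Consider PRGs that map $n\le\poly(m)$ bits to $mn$ bits. We call them \emph{polynomial-stretch PRGs} with \emph{stretch factor} $m$.

\begin{theorem}[See Section~\ref{sec:prg}]\label{thm:prg}
Let $d(\lambda)/\log\lambda$ be positive and non-decreasing. PRFs of bounded fan-in depth $O(d(\lambda))$ exist if and only if, for every $\epsilon>0$, some polynomial-stretch PRG has depth at most $\epsilon\, d(m)$ for all large $m$. If some polynomial-stretch PRG is in $\NC^0$, then PRFs exist in $\AC^0[2]$.
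\end{theorem}

A WPRF or synthesizer of depth $O(d)$ gives such generators directly (Lemma~\ref{lem:synth}). Hence Theorem~\ref{thm:prg} contains the depth-preserving theorem of~\cite{DJK26a}. It also covers every polynomial-stretch PRG of depth $o(\log m)$.

\begin{corollary}[See Section~\ref{sec:lpn}]\label{cor:main}
Let $\epsilon>0$ be any constant.
\begin{enumerate}
\item If LPN is hard at noise rate $n^{-\epsilon}$, there are PRFs in $\AC^0[2]$.
\item If LWE is hard at modulus-to-noise ratio $n^{\epsilon}$, there are PRFs in $\TC^0$.
\end{enumerate}
\end{corollary}

These are exactly the assumptions under which~\cite{DJK26a} reaches $\NC^1$, and $\AC^0[2]\subsetneq\TC^0\subseteq\NC^1$. Under LPN, then, $\AC^0[2]$ cannot be learned in polynomial time with membership queries, although it can in quasipolynomial time~\cite{CIKK16}.

\paragraph{The extra hypotheses are needed.}
One would most like to drop near-linearity from Theorem~\ref{thm:linear}, and to allow any $\NC^1$ generator in Theorem~\ref{thm:prg}. We rule out both for fully black-box constructions.

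\begin{theorem}[Informal; see Section~\ref{sec:lower}]\label{thm:lowerinformal}
There is no fully black-box construction of a PRF that uses
\begin{enumerate}
\item $O(1)$ rounds of calls to a WPRF; or
\item $O(\log\lambda)$ rounds of calls to a PRG, where a call with stretch factor $\sigma\ge2$ lasts $\lceil\log\sigma\rceil$ rounds.
\end{enumerate}
Each round may contain polynomially many calls, and the reduction may have any polynomial complexity.
\end{theorem}

Item~1 excludes a black-box $\TC^0$ analogue of the theorem of~\cite{DJK26a}, whose $\omega(1)$ levels are therefore optimal. For polynomial $\sigma$, item~2 excludes a black-box construction of $\NC^1$ PRFs from $\NC^1$ PRGs. For $\sigma=2$, it shows that the $\omega(\log\lambda)$ calls made by GGM with Levin's hashing~\cite{Lev87} are optimal. This answers the question studied in~\cite{BMM24,ADV26}.

\paragraph{What remains open.}
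The lower bounds do not apply to non-black-box constructions. We do not improve the CDH result of~\cite{DJK26a}. As in that work, our PRFs are proved secure against polynomial-size adversaries, and circuits may be non-uniform.

\subsection{More Related Work}

\paragraph{Constructions.}
Yu and Steinberger~\cite{YS16} used LPN to reach slowly growing depth with parity gates. Before~\cite{DJK26a}, $\NC^1$ WPRFs were known from LPN~\cite{DJK25}, and $\NC^1$ PRFs from structured variants of it~\cite{DJK25,DJK26b}. The $\AC^0[2]$ candidate of Ball et al.~\cite{BDE26} aims at stronger quantitative security than we prove, under a new conjecture.

Qian~\cite{Qia26} recently derived $\TC^0$ pseudorandomness from worst-case lattice problems. To our knowledge the primitive built there is a weak PRF. We accordingly claim no novelty for the existence of lattice-based \emph{weak} PRFs in $\TC^0$.

\paragraph{Lower bounds.}
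Miles and Viola~\cite{MV15} treated constructions that output one bit of one PRG call. Beimel, Malkin, and Mazor~\cite{BMM24} treated tree-shaped constructions. The closest work is by Alon, Dinur, and Venkitasubramaniam~\cite{ADV26}. For one-bit outputs they rule out $o(n/\log n)$ non-adaptive calls, provided that the number of times the reduction runs the adversary does not depend on the adversary's query complexity. Their bounds also cover weak PRFs as the target. Without the proviso on the reduction, even the case of one call was open. Soni and Tessaro~\cite{ST20} proved related limitations for constructions from non-adaptive PRFs.

\section{Technical Overview}

\paragraph{One polynomial at a time.}
It suffices to build, for each constant $c$, a pseudorandom truth table of length $\lambda^c$ whose entries are computed in a depth and size that \emph{do not depend on $c$}. Hashing into these tables and XORing the results gives a PRF. Combiners over all query bounds appear in~\cite{BH15,DS15}, and the hashing is Levin's~\cite{Lev87}.

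\paragraph{Idea 1: Guess where the tree is nonlinear.}
A tapered tree with $c$ levels gives a table of length $\lambda^c$. If the WPRF were linear in its key, the root would be an explicit sum of products, which has constant depth. A nearly linear WPRF deviates from linearity at a few nodes. We try all possible lists of deviations in parallel, compute all node values from each list by linear algebra, and check the node equations. Guessing intermediate values to save depth goes back to Nepomnja\v{s}\v{c}i\u{\i}~\cite{Nep70}.

The difficulty is to keep the number of lists bounded by a fixed polynomial. Suppose level $i$ uses dimension $n_i$. Except with probability $\lambda^{-2c}$, it has $O(c\log\lambda/\log n_i)$ deviations. Each takes only $O(\log n_{i+1})$ bits to describe, since the part of the tree above level $i$ is small. With steep enough tapering, the whole list fits in $\log\lambda$ bits. Thus tapering, which~\cite{DJK26a} uses to sum depths, here compresses the guess.

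\paragraph{Idea 2: Compute the wiring first.}
Unroll GGM for a shallow PRG into a formula over the key bits. The input determines only the labels of this formula, through a chain of pointers. The chain does not involve the key, and it can be followed in constant depth. This removes the cost of selecting a block at each level.

\paragraph{Idea 3: An adversary that tolerates lies.}
For the lower bounds, our inefficient adversary scores a table by how well it is explained by executions in which the oracle sometimes lies. Real tables need no lies, and random tables need many. We combine the explanations by a soft maximum, as in the exponential mechanism~\cite{MT07}, with a different temperature in each round. A challenge planted at a hidden point then changes the score by an \emph{exponentially} small amount on average. Comparing a score with a random threshold is an idea from~\cite{ADV26}. The exponentially small sensitivity is what lets us handle arbitrary reductions.

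\section{Preliminaries}

\paragraph{Notation.}
Logarithms are binary, and $[n]=\{1,\dots,n\}$. We take $\lambda$ to be a power of two, rounding up otherwise. For a power of two $q$, let $\T_q=\{0,1/q,\dots,(q-1)/q\}\subseteq\mathbb R/\mathbb Z$. For $z\in\mathbb R/\mathbb Z$, let $\|z\|$ be its distance from $0$, let $\rd{z}{q}$ be $z$ rounded down to $\T_q$, and put $\msb(z)=2\rd z2\in\bits$.

We use two elementary facts. First, if $P\mid Q$, $\eta\in\T_Q$ is fixed, and $z$ is uniform in $\T_Q$, then
\begin{equation}\label{eq:round}
\Pr\bigl[\rd{z+\eta}{P}\ne\rd zP\bigr]\le P\|\eta\|,
\end{equation}
because each of the $P$ rounding boundaries is crossed by $Q\|\eta\|$ values of $z$. Second, if $N$ independent events each have probability at most $\nu$, then at least $t$ of them occur with probability at most $(N\nu)^t$.

\paragraph{Circuit model.}
The class $\AC^0$ consists of polynomial-size, constant-depth circuits with unbounded fan-in AND and OR gates, and NOT gates. Adding parity gates gives $\AC^0[2]$, and adding majority gates gives $\TC^0$. Comparing integers and selecting an entry of a list are in $\AC^0$. Any function of $b$ bits has a DNF of size $2^{O(b)}$. Iterated addition and iterated multiplication of integers are in $\TC^0$~\cite{HAB02}.

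\paragraph{Pseudorandomness.}
A keyed family $F_\lambda(k,\cdot)\colon\bits^\lambda\to\bits$ with polynomial-size circuits is a \emph{PRF} if polynomial-size oracle circuits distinguish it from a random function with negligible advantage. The key is a uniform bit string and is an input of the evaluation circuit. Independent copies give longer outputs.

A family $W_n$ is a \emph{WPRF} if any polynomial number of pairs $(r_j,W_n(k,r_j))$ with uniform $r_j$ is pseudorandom. By a hybrid argument, the matrix $(W_n(k_i,r_j))_{i,j}$ for polynomially many independent keys is then pseudorandom, even given the $r_j$. A \emph{synthesizer} is a family for which this matrix is pseudorandom when the $r_j$ are hidden.

\begin{lemma}[Guess and verify]\label{lem:verify}
Suppose each node of a rooted tree has a label that is a prescribed function of the circuit's input and of its children's labels. Given a list of candidate labelings, one can output the true labeling if it is on the list, and zero otherwise. This takes one parallel evaluation of each node function per candidate, followed by an $\AC^0$ circuit.
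\end{lemma}
\begin{proof}
Check every node equation for every candidate. By induction from the leaves, only the true labeling passes. Output the bitwise OR of the candidates that pass.
\end{proof}

\subsection{From Tables to PRFs}

\begin{definition}
For a constant $c$, a \emph{$c$-table} is a keyed family $T_\lambda(k,\cdot)\colon\bits^{c\log\lambda}\to\bits$ such that polynomial-size circuits distinguish its whole truth table from uniform with advantage $O(\lambda^{-c})$.
\end{definition}

\begin{lemma}\label{lem:tables}
Let $K$ be a constant. Suppose that for every $c$ there is a $c$-table whose key length and circuit size are at most $\lambda^K$ for all large $\lambda$.
\begin{enumerate}
\item If these circuits are $\AC^0[2]$ (respectively $\TC^0$) circuits of depth at most $K$, there is a PRF in that class.
\item If they have bounded fan-in and depth at most $Kd(\lambda)$, where $d(\lambda)=\Omega(\log\lambda)$, there is a PRF of depth $O(d(\lambda))$.
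\end{enumerate}
\end{lemma}
\begin{proof}
Let the bounds hold for the $c$-table $T^{(c)}$ when $\lambda\ge\lambda_c$, where $\lambda_c\ge c$. Put
\[
F_\lambda(x)=\bigoplus_{c:\ \lambda_c\le\lambda}T^{(c)}_\lambda(k_c,H_cx).
\]
The key consists of independent keys $k_c$ and uniform matrices $H_c\in\mathbb F_2^{c\log\lambda\times\lambda}$. There are at most $\lambda$ summands, and we have added two layers of parities. So $F$ has the stated complexity.

Consider an adversary of size $\lambda^a$, and fix any $c$. For $\lambda\ge\lambda_c$, replace the $c$-th table by a uniform one. This changes the acceptance probability by $O(\lambda^{-c})$, since the rest of the experiment has polynomial size. New queries now receive fresh uniform bits until two of them collide under $H_c$. In the experiment where all new queries receive fresh bits, the queries are independent of $H_c$. A collision thus has probability at most $\lambda^{2a-c}$. The advantage is $O(\lambda^{2a-c})$ for every $c$, and so it is negligible.
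\end{proof}

\section{Collapsing the Tapered Tree: A Generic Construction}\label{sec:generic}

This section proves Theorem~\ref{thm:linear}.

\begin{definition}[Nearly linear WPRFs]\label{def:nl}
Let $q=q(n)$ be a polynomially bounded power of two, and let $\mathcal R_n$ be the set of bit strings of some polynomial length. A WPRF $W_n\colon\T_q^n\times\mathcal R_n\to\T_q$ is \emph{nearly linear} if there are a constant $\epsilon\in(0,1]$ and maps $\phi_n\colon\mathcal R_n\to\{0,\dots,q-1\}^n$ such that, for all large $n$,
\[
\E_{k,r}\bigl\|W_n(k,r)-\ip{\phi_n(r)}{k}\bigr\|\le n^{-\epsilon}.
\]
We require that either $q=2$ for all $n$, or $q\ge n^\epsilon$ for all large $n$. The WPRF is \emph{in} a circuit class if both $W$ and $\phi$ are.
\end{definition}

For $q=2$, this says that $W$ agrees with a parity of its key bits except with probability $2n^{-\epsilon}$. Fix such a $W$, and a constant $A\ge1$ with $q(n)\le n^A$ for large $n$. We build a $c$-table for each constant $c$. Throughout, $\lambda$ is large in terms of $c$.

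\begin{construction}\label{con:tree}
\textbf{Parameters.} Let $B=A+5$ and $\rho=\epsilon/(5Bc^2)$. For $i\in[c]$, put
\[
n_i=\lceil\lambda^{\rho^i}\rceil,\qquad q_i=q(n_i).
\]
If $q=2$, let $P_i=2$. Otherwise let $P_i$ be the least power of two that is at least $q_in_i^2$. Put $P_{c+1}=2$ and $Q=P_1$.

Take a tree with leaves at level $0$ and root at level $c$, in which each node of level $i\ge1$ has $n_i$ children. Level $i$ has $N_i=n_{i+1}\cdots n_c$ nodes.

\smallskip\noindent\textbf{Function key.} Each leaf $v$ holds a value $y_v\in\T_{P_1}$. Each node $v$ of level $i\ge1$ holds a pad $\pi_v\in\T_Q$ and inputs $r_{v,1},\dots,r_{v,\lambda}\in\mathcal R_{n_i}$. All of these are uniform and independent.

\smallskip\noindent\textbf{Evaluation.} The input is $x\in[\lambda]^c$. At a node $v$ of level $i$, let $\mathbf y\in\T_{P_i}^{n_i}$ list the children's values, let $k=\rd{\mathbf y}{q_i}$ coordinatewise, and let $r=r_{v,x_i}$. Set
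\begin{equation}\label{eq:node}
y_v=\rd{\,W_{n_i}(k,r)+\ip{\phi_{n_i}(r)}{\mathbf y-k}+\pi_v\,}{P_{i+1}}.
\end{equation}
The output is the bit $2y_{\rt}$.
\end{construction}

When $q=2$, equation~\eqref{eq:node} is just $y_v=W(\mathbf y,r)+\pi_v$. For large $q$, the extra term keeps $y_v$ close to a linear function of all of $\mathbf y$, including its low-order bits.

Since $N_iP_{i+1}=O(\lambda^{(A+4)\rho^{i+1}})$, we have
\begin{equation}\label{eq:small}
2(N_iP_{i+1}+1)\le\lambda^{B\rho^{i+1}}\qquad(0\le i\le c).
\end{equation}
As $B\rho\le\epsilon/5$, this gives $P_{i+1}\le n_i^\epsilon$ for $i\in[c]$. In both cases for $q$, therefore, $P_{i+1}\mid q_i\mid P_i\mid Q$. Also, the tree has at most $\lambda$ nodes.

\begin{lemma}[Security]\label{lem:treesec}
The truth table of Construction~\ref{con:tree} is indistinguishable from uniform, with negligible advantage.
\end{lemma}
\begin{proof}
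We show by induction on $i$ that, for a node $v$ of level $i$, the table $(x_1,\dots,x_i)\mapsto y_v$ is pseudorandom over $\T_{P_{i+1}}$. This holds at the leaves.

The children of $v$ use independent key material, so we may replace their tables by independent uniform tables. Each prefix $(x_1,\dots,x_{i-1})$ then has its own uniform key $k$, independent of $\mathbf y-k$. Since $n_i$ is polynomially related to $\lambda$, we may replace the matrix of values $W_{n_i}(k,r_{v,j})$ by a uniform matrix over $\T_{q_i}$, even given the inputs $r_{v,j}$. As $P_{i+1}\mid q_i$, rounding any shift of a uniform element of $\T_{q_i}$ gives a uniform element of $\T_{P_{i+1}}$.
\end{proof}

A \emph{guess} is a set $E$ of internal nodes together with a value $g_v\in\T_{P_{i+1}}$ for each $v\in E$, where $i$ is the level of $v$. Given the key and $x$, a guess defines
\begin{equation}\label{eq:predict}
\hat z_v=\begin{cases}
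y_v&\text{if $v$ is a leaf},\\
g_v&\text{if $v\in E$},\\
\pi_v+\ip{\phi_{n_i}(r_{v,x_i})}{\hat{\mathbf z}}&\text{otherwise},
\end{cases}
\end{equation}
where $\hat{\mathbf z}$ lists the values $\hat z_u$ at the children of $v$. The guess is \emph{correct} if $\rd{\hat z_v}{P_{i+1}}=y_v$ at every node. It is \emph{short} if, for each $i\in[c]$, it has fewer than $t_i=\lceil4c/(\epsilon\rho^i)\rceil$ nodes of level $i$.

\begin{lemma}[Short guesses suffice]\label{lem:short}
There are at most $\lambda$ short guesses. For each $x$, some short guess is correct except with probability $c\lambda^{-2c}$ over the key.
\end{lemma}
\begin{proof}
By \eqref{eq:small} and $t_i\le5c/(\epsilon\rho^i)$, the number of short guesses is at most
\[
\prod_{i=1}^c(N_iP_{i+1}+1)^{t_i}\le\lambda^{5Bc^2\rho/\epsilon}=\lambda.
\]

Fix $x$, and build a correct guess from the leaves upward. At a node $v$ of level $i$, write $\phi=\phi_{n_i}(r)$ and $z_v=\pi_v+\ip{\phi}{\hat{\mathbf z}}$. If $\rd{z_v}{P_{i+1}}\ne y_v$, put $v$ in $E$ with $g_v=y_v$. Equation~\eqref{eq:node} can be rewritten as
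\[
y_v=\rd{z_v+\eta_v}{P_{i+1}},\qquad
\eta_v=\bigl(W_{n_i}(k,r)-\ip{\phi}{k}\bigr)+\ip{\phi}{\mathbf y-\hat{\mathbf z}}.
\]
The pads make the children's values independent and uniform. So $k$ is uniform and independent of $r$, and the first term of $\eta_v$ has expected norm at most $n_i^{-\epsilon}$.

By correctness at the children, $\mathbf y=\rd{\hat{\mathbf z}}{P_i}$. If $q=2$, this means $\mathbf y=\hat{\mathbf z}$, and the second term vanishes. Otherwise the second term has norm at most $n_iq_i/P_i\le1/n_i$. Thus $\E\|\eta_v\|\le2n_i^{-\epsilon}$.

The pad $\pi_v$ makes $z_v$ uniform in $\T_Q$ and independent of $\eta_v$. By \eqref{eq:round},
\[
\Pr[v\in E]\le2P_{i+1}n_i^{-\epsilon}.
\]
This event depends only on the key material in the subtree of $v$. The events on one level are therefore independent, and at least $t_i$ of them occur with probability at most
\[
\bigl(2N_iP_{i+1}n_i^{-\epsilon}\bigr)^{t_i}\le\lambda^{-\epsilon\rho^it_i/2}\le\lambda^{-2c}.
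\]
A union bound over the levels finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Consider the following circuit.
\begin{enumerate}
\item Select all inputs $r_{v,x_i}$ and compute their images under $\phi$, in parallel.
\item For each short guess and each node $v$, compute $\hat z_v$ and round it. To do this, expand \eqref{eq:predict} into a sum with at most one term per node $u$ in the subtree of $v$. That term is a pad, a leaf value or a guessed value, multiplied by the coefficients on the path from $v$ to $u$. So $Q\hat z_v$ is a sum modulo $Q$ of at most $\lambda$ products of at most $c+1$ integers.
\item Apply Lemma~\ref{lem:verify} to these labelings, and output the label of the root.
\end{enumerate}
Steps 2 and 3 use only sums, products and one parallel layer of calls to $W$. They are in $\TC^0$. When $q=2$, the sums are parities and the products are ANDs. All of $c+1$, $n_i$, $Q$, the number of nodes and the number of guesses are at most $\lambda$. Hence the depth is at most $K$, and the size and key length are at most $\lambda^K$, for a constant $K$ that does not depend on $c$.

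By Lemma~\ref{lem:short}, the circuit agrees with Construction~\ref{con:tree} on all $\lambda^c$ inputs, except with probability $c\lambda^{-c}$. By Lemma~\ref{lem:treesec} it is a $c$-table. Now apply Lemma~\ref{lem:tables}.
\end{proof}

\section{Constant-Depth PRFs from LPN and LWE}\label{sec:lpn}

We treat the two assumptions together. In this section $\kappa$ is the dimension.

\begin{definition}[Noisy linear equations]\label{def:nle}
Let $\delta\in(0,1]$ be a constant. Let $q=q(\kappa)$ be a polynomially bounded power of two, with either $q=2$ throughout or $q\ge\kappa^\delta$. Let $\chi$ be a distribution on $\T_q$ with $\E_{e\sim\chi}\|e\|\le\kappa^{-\delta}$ for large $\kappa$. The \emph{$(q,\chi)$-assumption} states that, for uniform $s\in\T_q^\kappa$, any polynomial number of samples $(a,\ip as+e)$ is pseudorandom. Here each sample has a fresh uniform $a\in\{0,\dots,q-1\}^\kappa$ and a fresh $e\sim\chi$.
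\end{definition}

LPN with noise rate $\kappa^{-\epsilon}$ is the case $q=2$. For LWE~\cite{Reg09} we use the formulation in~\cite{DJK26a}. The modulus is a polynomially bounded power of two, and the noise is a Gaussian of standard deviation $\alpha=\kappa^{-\epsilon}$ rounded to $\T_q$, where $\alpha q\ge2\sqrt\kappa$. Then $\E\|e\|\le2\alpha$ and $q\ge1/\alpha$. In both cases we may take $\delta=\min(1,\epsilon/2)$.

The next construction is a tree form of the noise-chaining method of Kim~\cite{Kim20} and of~\cite{DJK25,DJK26a}, and the security proof follows their pattern. What we add is its evaluation in constant depth.

\begin{construction}\label{con:wprf}
\textbf{Parameters.} Let $b=\lceil\log\kappa\rceil^2$, $t=\lceil\log\log\kappa\rceil$ and $\nu=2\kappa^{-\delta}$. Take a complete $b$-ary tree of height $t$. It has at most $2b^t=\kappa^{o(1)}$ nodes.

\smallskip\noindent\textbf{Sampler.} Define $S\colon\bits^b\to\T_q$ by comparing its argument with the cumulative probabilities of $\chi$, rounded to $b$ bits and hardwired. Then $S$ is in $\AC^0$. On a uniform argument $U$, it is within statistical distance $q2^{-b}$ of $\chi$. In particular $\E\|S(U)\|\le\nu$ for large $\kappa$.

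\smallskip\noindent\textbf{Function key.} Each node $v$ holds uniform $s_v\in\T_q^\kappa$ and $p_v\in\T_q$.

\smallskip\noindent\textbf{Evaluation.} On input $a$, let $z_v=\ip a{s_v}+p_v$. At a leaf, set $y_v=z_v$. At a node with children $u_1,\dots,u_b$, set
\[
y_v=z_v+S(\beta_{u_1},\dots,\beta_{u_b}),\qquad\text{where }\beta_u=\msb(y_u).
\]
The output is $y_{\rt}$.
\end{construction}

For fixed $a$, the $z_v$ are independent and uniform. So every $y_v$ is uniform, and every call to $S$ has a uniform argument.

\begin{lemma}[Security]\label{lem:wprfsec}
Under the $(q,\chi)$-assumption, Construction~\ref{con:wprf} is a WPRF.
\end{lemma}
\begin{proof}
In hybrid $H_j$, the nodes of height $j$ receive fresh uniform values in every sample, and higher nodes are evaluated as usual. Thus $H_t$ is the ideal experiment.

In $H_j$, the noise terms at height $j+1$ are independent and negligibly far from $\chi$. The values at that height are therefore noisy linear samples under independent secrets, shifted by the pads. A hybrid over these nodes shows that $H_j$ and $H_{j+1}$ are indistinguishable.

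It remains to compare the real experiment with $H_0$. Run both with the same key and the same fixed input $a$. Let $\theta_j$ be the probability that $\beta_v$ differs between the two runs at a node $v$ of height $j$. If it differs, then $\beta_u$ differs at some child $u$, and in at least one run the noise at $v$ changes $\msb(z_v)$.

Condition on all the randomness in the subtree of $u$. In each run, the other $b-1$ arguments of $S$ are still uniform, so the noise has expected norm at most $2\nu$. By \eqref{eq:round}, it changes $\msb(z_v)$ with probability at most $4\nu$. Hence $\theta_j\le8b\nu\,\theta_{j-1}$. The two outputs differ with probability at most $b\,\theta_{t-1}\le b(8b\nu)^{t-1}$, which is negligible. Take a union bound over the samples.
\end{proof}

\begin{lemma}[Constant-depth evaluation]\label{lem:wprfdepth}
There is a $\TC^0$ circuit that, for every $a$, agrees with Construction~\ref{con:wprf} except with negligible probability over the key. If $q=2$, the circuit is in $\AC^0[2]$.
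\end{lemma}
\begin{proof}
Call $v$ \emph{flipped} if $\beta_v\ne\msb(z_v)$. By \eqref{eq:round}, this has probability at most $2\nu$. Leaves are never flipped, and nodes of equal height are flipped independently. So some height has $t$ or more flipped nodes with probability at most $t(2\nu b^t)^t$, which is negligible.

The number of sets of internal nodes with fewer than $t$ nodes at each height is at most $(b^t+1)^{t^2}=2^{O((\log\log\kappa)^4)}=\kappa^{o(1)}$. Compute all $z_v$ in parallel. For each such set $E$, form the candidate bits $\msb(z_v)\oplus\mathbf 1[v\in E]$. Lemma~\ref{lem:verify} recovers the true bits $\beta_v$, and one more call to $S$ gives $y_{\rt}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Given $n$, put $\kappa=\lfloor\sqrt n\rfloor$. For large $n$ the key has at most $2b^t(\kappa+1)\le n$ coordinates, and we pad it to $n$. The circuit of Lemma~\ref{lem:wprfdepth} is a WPRF by Lemma~\ref{lem:wprfsec}.

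Its expected distance from $z_{\rt}$ is at most $\nu$ plus a negligible term, hence at most $n^{-\delta/3}$. Moreover $z_{\rt}$ is a linear form in the key, with coefficients $(a,1,0,\dots,0)$. The modulus is either $2$ or at least $\kappa^\delta\ge n^{\delta/3}$. So the WPRF is nearly linear, and Theorem~\ref{thm:linear} applies.
\end{proof}

\section{Low-Depth PRFs from Shallow PRGs}\label{sec:prg}

Formally, a polynomial-stretch PRG is a family $G_m\colon\bits^n\to(\bits^n)^m$, indexed by powers of two $m$. Its seed length $n$ and its circuit size are at most $m^A$ for a constant integer $A$, and circuits of size $\poly(m)$ distinguish its output from uniform with negligible advantage. A PRG from $n$ to $n^{1+\delta}$ bits gives such a family, by taking $n=\lceil m^{1/\delta}\rceil$ and truncating. In this section, circuits have bounded fan-in unless we name another class.

\begin{lemma}\label{lem:synth}
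Let $d$ be as in Theorem~\ref{thm:prg}. A synthesizer of depth $O(d)$ gives, for every $\epsilon>0$, a polynomial-stretch PRG of depth at most $\epsilon\,d(m)$.
\end{lemma}
\begin{proof}
Keep one output bit. At parameter $\kappa$, let keys and inputs have length $\kappa^K$ (after padding), and let the depth be at most $Kd(\kappa)$. Assume $\epsilon\le1\le K$, and take $\kappa=\lfloor m^{\epsilon/K}\rfloor$. The seed consists of $I=2m\kappa^K$ keys and $I$ inputs, so $n=2I\kappa^K$. The output is the matrix of all $I^2=mn$ evaluations. Its depth is at most $Kd(\kappa)\le K\,d(m)\log\kappa/\log m\le\epsilon\,d(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
Every PRF is a synthesizer, so Lemma~\ref{lem:synth} gives the ``only if'' direction. For the other claims we build a $c$-table for every $c$ and apply Lemma~\ref{lem:tables}.

Take a PRG $G$ of depth $\Delta$, to be specified below, with exponent $A$. Put
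\[
h=c(A+1),\qquad\ell=h^2,\qquad\log m=\lceil c\log\lambda/\ell\rceil.
\]
For large $\lambda$ we have $m\le\lambda$ and $\lambda^c\le m^\ell\le\lambda^{2c}$, and so
\begin{equation}\label{eq:blocks}
m^{h(A+1)}=m^{\ell/c}\le\lambda^2.
\end{equation}
The key is a seed $y_0\in\bits^n$. On input $x\in[m]^\ell$, let $y_i$ be block $x_i$ of $G_m(y_{i-1})$, and output the first bit of $y_\ell$. The truth table is pseudorandom by the GGM hybrid argument, because $m$ is polynomially related to $\lambda$. Restricting it to $\lambda^c$ inputs gives a $c$-table. We now bound its complexity.

\smallskip\noindent\emph{Case 1: $d(\lambda)/\log\lambda\to\infty$.}
Choose $G$ with $\Delta\le d(m)/c$, and evaluate level by level. By monotonicity, $\ell\Delta\le\ell\,d(\lambda)\log m/(c\log\lambda)\le2d(\lambda)$. The selections add depth $O(c\log\lambda)$, which is at most $d(\lambda)$ for large $\lambda$. By \eqref{eq:blocks}, the size is at most $\lambda^3$.

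\smallskip\noindent\emph{Case 2: $d(\lambda)=\Theta(\log\lambda)$.}
Choose $G$ with $1\le\Delta\le(\log m)/c$. Write each output bit of $G_m$ as a complete binary formula of depth $\Delta$, with gates labeled by binary Boolean functions and leaves labeled by seed positions. Substitution expresses our output as a complete binary formula of depth $\ell\Delta\le2\log\lambda$ in the bits of $y_0$. Its shape is fixed, and only its labels depend on $x$.

Fix one of its at most $2\lambda^2$ positions. The path to that position visits bit $u_\ell=1$ of $y_\ell$, then some bit $u_{\ell-1}$ of $y_{\ell-1}$, and so on. We have $u_{i-1}=\Gamma_i(x_i,u_i)$, where the maps $\Gamma_i\colon[m]\times[n]\to[n]$ are fixed by the path. The label is determined by the last pointer $u_i$ on the path and, for a gate, by $x_i$.

Cut this chain of at most $\ell$ steps into at most $h$ blocks of at most $h$ steps. The composed map of one block has at most $nm^h\le\lambda^2$ arguments, so it is a lookup table. There are at most $n^h\le\lambda^2$ choices for the pointers at the ends of the blocks. Both bounds follow from \eqref{eq:blocks}. By Lemma~\ref{lem:verify}, we can compute the label, and for a leaf the key bit it names, by an $\AC^0$ circuit whose depth and size exponent are absolute constants. With bounded fan-in this takes depth $O(\log\lambda)$.

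Do this for all positions in parallel, and then evaluate the formula with the computed gate labels. This takes a further depth of $O(\ell\Delta)=O(\log\lambda)$. None of the constants depends on $c$.

\smallskip\noindent\emph{Case 3: $G$ is in $\NC^0$.}
Proceed as in Case 2. Now $\ell\Delta$ does not depend on $\lambda$, so the last stage is a function of a bounded number of bits. We compute it by a DNF of bounded size. The table is then in $\AC^0$, with depth and size exponent independent of $c$. Lemma~\ref{lem:tables} gives a PRF in $\AC^0[2]$.
\end{proof}

\section{Lower Bounds on Generic Constructions}\label{sec:lower}

We consider two kinds of oracle $O$.
\begin{itemize}
\item A \emph{WPRF oracle} consists of functions $W_n\colon\bits^n\times\bits^n\to\bits$. Parallel calls give WPRFs with longer outputs.
\item A \emph{PRG oracle} consists of functions $G_n\colon\bits^n\to\bits^{\sigma(n)n}$, for a polynomially bounded integer $\sigma(n)\ge2$.
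\end{itemize}

\begin{definition}
A \emph{$D$-round construction} is an oracle algorithm $F^O_\lambda(k,x)$ with $x\in\bits^\lambda$ and one output bit. A polynomial $M=M(\lambda)\ge\lambda$ bounds the key length, the number of calls and the length of each call, whatever answers are received. Other computation is unrestricted.

The calls issued in a round depend only on $k$, $x$ and the answers delivered in earlier rounds. A call to $W$ is answered at the end of the same round. A call to $G_n$ issued in round $j+1$ is answered at the end of round $j+\lceil\log\sigma(n)\rceil$. The output is produced after round $D$.
\end{definition}

A constant-depth circuit with WPRF gates has $O(1)$ rounds. A circuit of depth $O(\log\lambda)$, in which a $G_n$ gate counts as depth $\Omega(\log n)$, has $O(\log\lambda)$ rounds.

Our adversary $\mathcal A$ is deterministic and queries a fixed list of inputs. Black-box access to it, including rewinding, amounts to submitting $\lambda$ and a table $T$ of answers, and receiving one bit. A \emph{reduction} $R$ receives a challenge for $O$ at parameter $n$, and may query $O$ and $\mathcal A$. We ask only that some polynomial $p=p(n)$ bound its number of queries, the length of its tables and the number of WPRF samples in its challenge. This polynomial may depend on $F$ and on the number of queries that $\mathcal A$ makes.

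In a fully black-box construction, the reduction must break $O$ whenever $\mathcal A$ breaks $F^O$. So the following theorem implies Theorem~\ref{thm:lowerinformal}.

\begin{theorem}\label{thm:lower}
Let $F$ be an $O(1)$-round construction from a WPRF oracle, or an $O(\log\lambda)$-round construction from a PRG oracle. There is a distribution on pairs $(O,\mathcal A)$ with the following properties.
\begin{enumerate}
\item For every pair and all large $\lambda$, the adversary $\mathcal A$ makes $\poly(\lambda)$ queries and distinguishes $F^O$ from a random function with advantage at least $1-2^{-\lambda}$.
\item For every reduction $R$, with probability $1$ the advantage of $R^{O,\mathcal A}$ against $O$ is at most $2^{-n/8}$ for all large $n$.
\end{enumerate}
\end{theorem}

\subsection{The Adversary}

Fix $\lambda$. Put $L_0=8M$ and, for $i\in[D]$,
\[
L_i=20M L_{i-1}^2\quad\text{(WPRF case)},\qquad L_i=32L_{i-1}\quad\text{(PRG case)}.
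\]
Let $J=3L_D$ and $N=JM$. Both are polynomially bounded. Note that $L_i\ge2L_{i-1}$ and $L_i\ge M+i$. We assume $\lambda$ is large enough that $J\le2^\lambda$ and $2\log N+4\le M$. For smaller $\lambda$, the adversary always rejects.

\paragraph{The tree of executions.}
Run $F$ in parallel on the first $J$ inputs, merging identical calls issued in the same round. There are at most $N$ calls in all.

The children of the root are the keys, which have level $0$. A node of level $i$ is a history $h=(k,a_1,\dots,a_i)$, where $a_j$ is an \emph{arbitrary} vector of answers to the calls due in round $j$. A node of level $i<D$ determines the calls issued in round $i+1$, and we say that it \emph{issues} them. A node of level $D$ is a leaf and determines an output table in $\bits^J$. This tree does not depend on the oracle.

\paragraph{Weights.}
A \emph{lie} is an answer that differs from the oracle's. A lie about a call with a $b$-bit answer has price $2(b+\log N+1)$. The weight $w(h,a)$ of the edge from $h$ to $(h,a)$ is the total price of the lies in $a$. Edges leaving the root have weight $0$. Every other internal node has an outgoing edge of weight $0$ and satisfies
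\begin{equation}\label{eq:kraft}
\sum_a2^{-w(h,a)/2}\le\Bigl(1+\frac1{2N}\Bigr)^N<2.
\end{equation}

\paragraph{Scores.}
Given $T\in\bits^J$, let $V(h)=0$ at leaves with output $T$, and $V(h)=-1$ at the other leaves. If the children of $h$ have level $i$, let
\begin{equation}\label{eq:value}
V(h)=\frac1{L_i}\log\sum_a2^{L_iV(h,a)-w(h,a)}.
\end{equation}
We choose $O$ uniformly at random. Independently, for each pair $(\lambda,T)$, we choose a uniform threshold $\theta_{\lambda,T}\in[-1/2,0]$. The adversary queries the first $J$ inputs, obtains a table $T$, and accepts if $V(\rt)\ge\theta_{\lambda,T}$.

\begin{lemma}\label{lem:wins}
We have $-1\le V\le1/4$ at every node, even if the outgoing weights of different nodes come from different oracles. Moreover, item~1 of Theorem~\ref{thm:lower} holds.
\end{lemma}
\begin{proof}
Following edges of weight $0$ shows that $V\ge-1$. It also shows that $V(\rt)\ge0$ when $T$ is a table of $F^O$, so real tables are accepted.

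By \eqref{eq:kraft}, at an internal node other than the root,
\[
V(h)\le\frac1{L_i}+\max_a\Bigl(V(h,a)-\frac{w(h,a)}{2L_i}\Bigr).
\]
At the root, $V(\rt)\le M/L_0+\max_kV(k)$. The additive terms sum to at most $1/4$, which gives $V\le1/4$.

The same inequalities give $V(\rt)\le-3/4$ unless some leaf with output $T$ has edge weights satisfying $\sum_iw_i/(2L_i)\le1$. Such a leaf has $\sum_iw_i/2\le L_D$. By \eqref{eq:kraft}, the sum of $2^{-\sum_iw_i/2}$ over all leaves is at most $2^{M+D}$. So at most $2^{M+D+L_D}\le2^{2L_D}$ leaves satisfy the weight bound. A uniform $T$ is thus accepted with probability at most $2^{2L_D-J}=2^{-L_D}\le2^{-\lambda}$.
\end{proof}

\subsection{Stability of the Score}

\begin{lemma}\label{lem:stable}
Fix $T$ and weights $w$. Let $w'$ be random weights, with scores $V'$. Suppose that a random set of nodes of levels $0,\dots,D-1$ is marked, each node with probability at most $\eta$. Suppose that for some $u\ge0$ the following always hold at every node $h$ with no marked proper ancestor.
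\begin{enumerate}
\item[(a)] If $h$ is unmarked, then $w'=w$ on its outgoing edges.
\item[(b)] If $h$ is marked and has level $j$, then $\sum_{i>j}|w'_i-w_i|/L_i\le u/L_j$ on every path from $h$ to a leaf. Here $w_i$ is the weight of the edge entering level $i$.
\end{enumerate}
Then $\E|V'(\rt)-V(\rt)|\le D\eta2^u$.
\end{lemma}
\begin{proof}
Write $\Delta=V'-V$. If the children of $h$ have level $i$, let $\mu_h(a)$ be the probability distribution proportional to $2^{L_iV(h,a)-w(h,a)}$. It is not random. When $w'=w$ on the edges leaving $h$, we have $2^{L_i\Delta(h)}=\sum_a\mu_h(a)2^{L_i\Delta(h,a)}$. Using Jensen's inequality for the case $\Delta(h)<0$, we get
\begin{equation}\label{eq:jensen}
2^{L_i|\Delta(h)|}\le\sum_a\mu_h(a)\,2^{L_i|\Delta(h,a)|}.
\end{equation}
Define $Y(h)=1$ at leaves, $Y(h)=2^u$ at marked nodes, and $Y(h)=\sum_a\mu_h(a)Y(h,a)$ at all other nodes. We claim that $2^{L_j|\Delta(h)|}\le Y(h)$ for each node $h$ of level $j\geq0$ with no marked proper ancestor.

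At a leaf, $\Delta(h)=0$. At a marked node the claim follows from (b), since \eqref{eq:value} always gives
\[
|\Delta(h)|\le\max_a\bigl(|\Delta(h,a)|+|w'(h,a)-w(h,a)|/L_i\bigr).
\]
At an unmarked node it follows by induction from (a), \eqref{eq:jensen} and $L_j\le L_{j+1}$. One more use of \eqref{eq:jensen} gives $2^{L_0|\Delta(\rt)|}\le Y(\rt)$.

At every internal node, $Y(h)\le2^u\mathbf 1[h\text{ marked}]+\sum_a\mu_h(a)Y(h,a)$. Taking expectations level by level gives $\E Y(\rt)\le1+D\eta2^u$. Finally, $2^{L_0x}\ge1+x$ for $x\ge0$.
\end{proof}

We now plant a challenge in the oracle. In the PRG case, given $y\in\bits^{\sigma(n)n}$, let $O'$ be $O$ changed so that $G_n(s^*)=y$. In the WPRF case, given samples $(r_i,b_i)_{i\in[p]}$, let $O'$ be $O$ changed so that $W_n(s^*,r_i)=b_i$, using the first occurrence of any repeated $r_i$. In both cases $s^*\in\bits^n$ is uniform. Let $w',V'$ be the weights and scores for $O'$.

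\begin{lemma}\label{lem:plant}
Let $p$ be a polynomial and let $n$ be large. For every $O$, except with probability $p2^{-n}$ over a uniform challenge, all pairs $(\lambda,T)$ with $J\le p$ satisfy
\[
\E_{s^*}|V'(\rt)-V(\rt)|\le p^32^{-n/2}.
\]
\end{lemma}
\begin{proof}
Since $J\le p$, we have $\lambda,D\le p$ and $N\le p^2$. Mark a node if it issues a call at parameter $n$ whose seed, or key, is $s^*$. Each node is marked with probability at most $\eta=N2^{-n}$, and condition (a) of Lemma~\ref{lem:stable} holds.

\smallskip\noindent\emph{PRG case.}
Write $\sigma=\sigma(n)$ and $t=\lceil\log\sigma\rceil$. For large $n$, a lie about $G_n(s^*)$ has price at most $4\sigma n$. Consider a marked node of level $j$ with no marked proper ancestor. Below it, calls to $s^*$ are answered in rounds $j+t$ and later, at most one per round. Since $32^t\ge16\sigma$, on every path
\[
\sum_{i>j}\frac{|w_i'-w_i|}{L_i}\le\sum_{i\ge j+t}\frac{4\sigma n}{L_i}\le\frac{8\sigma n}{32^tL_j}\le\frac{n}{2L_j}.
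\]
Lemma~\ref{lem:stable} with $u=n/2$ gives the bound $DN2^{-n/2}$, for every challenge.

\smallskip\noindent\emph{WPRF case.}
If $n>M$, no call has parameter $n$, and $V'=V$. So assume $n\le M$. Each lie has price $2\log N+4\le M$. The oracles may now differ at $p$ points, and we first show that the nodes that matter see few of them.

Call a node \emph{light} if, for every $i\ge1$, the edge entering level $i$ on its path (if any) has $w_i\le8L_i$. This notion depends on $O$ but not on the challenge or on $T$. By \eqref{eq:kraft}, level $j$ has at most $2^{M+j+8L_j}\le2^{9L_j}$ light nodes. The calls issued by one node contain at most $N$ inputs. They include $r_i$ for at least $10L_j$ indices $i$ with probability at most $(pN2^{-n})^{10L_j}\le2^{-10L_j}$. So this happens at some light node with probability at most $\sum_j2^{-L_j}\le2^{-n}$.

We exclude this event for every relevant $\lambda\le p$, at a total cost of $p2^{-n}$. Then every edge leaving a light node of level $j$ satisfies
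\begin{equation}\label{eq:light}
|w'-w|\le10ML_j=\frac{L_{j+1}}{2L_j}.
\end{equation}

Let $w''$ equal $w'$ on edges leaving light nodes, and $w$ on all other edges. Let $V''$ be its scores. By \eqref{eq:light}, the weights $w''$ satisfy condition (b) with $u=1$, because $\sum_{i\ge j}1/(2L_i)\le1/L_j$. Lemma~\ref{lem:stable} gives
\[
\E_{s^*}|V''(\rt)-V(\rt)|\le2DN2^{-n}.
\]

It remains to compare $V''$ with $V'$. Let $h$ be light, with children of level $i\ge1$. The two weight functions agree on the edges leaving $h$. By \eqref{eq:light}, an edge to a child that is not light has $w'\ge7L_i$. By \eqref{eq:kraft} and Lemma~\ref{lem:wins}, these children contribute at most $2\cdot2^{L_i/4-7L_i/2}$ to the sum in \eqref{eq:value}, for either $V'$ or $V''$. The whole sum is at least $2^{-L_i}$, so their share is at most $2^{-L_i}$.

Deleting these children therefore lowers each of $V'(h)$ and $V''(h)$ by an amount between $0$ and $2^{-L_i}$. Hence
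\[
|V'(h)-V''(h)|\le2^{-L_i}+\max_{(h,a)\text{ light}}|V'(h,a)-V''(h,a)|.
\]
All keys are light, so induction gives $|V'(\rt)-V''(\rt)|\le\sum_{i\ge1}2^{-L_i}\le2^{-n}$. The total is $(2DN+1)2^{-n}\le p^32^{-n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Item~1 is part of Lemma~\ref{lem:wins}. For item~2, sample $O$, the thresholds, a uniform challenge, the coins of $R$ and the point $s^*$, all independently. Running $R$ with $O$ is the ideal experiment. Running it with $O'$, and with the adversary defined by $O'$ and the same thresholds, is the real experiment. This is exact in the PRG case. In the WPRF case there is a statistical error of at most $p^22^{-n}$, from repeated inputs $r_i$.

The two runs coincide unless some query of the ideal run is answered differently in the real experiment. The ideal run is independent of $s^*$. So a query to $O$ involves $s^*$ with probability at most $p2^{-n}$.

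Next consider a query $(\lambda,T)$ to $\mathcal A$, made for the first time. Its threshold is still uniform in $[-1/2,0]$ given the oracle, the challenge, $s^*$ and the run so far. The two answers therefore differ with conditional probability at most $2|V'(\rt)-V(\rt)|$. As $(\lambda,T)$ is independent of $s^*$, Lemma~\ref{lem:plant} bounds the expectation of this quantity.

Let $\alpha_R(n)$ be the signed advantage of $R$ for a fixed pair $(O,\mathcal A)$. Summing over the queries, we have shown that every reduction satisfies
\[
|\E\,\alpha_R(n)|\le\poly(n)\,2^{-n/2}.
\]

To remove the sign, we use the squaring argument of~\cite{BG11}. Let $R'$ first use $O$ to prepare its own challenge, real or ideal with equal probability, and test whether $R$ classifies it correctly. It then runs $R$ on the actual challenge, and flips the answer if the test failed. The test succeeds with probability $(1+\alpha_R)/2$, so $\alpha_{R'}=\alpha_R^2$.

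Since $R'$ is also a reduction, $\E\,\alpha_R^2\le\poly(n)2^{-n/2}$. By Markov's inequality, $|\alpha_R(n)|>2^{-n/8}$ has probability at most $\poly(n)2^{-n/4}$. This is summable, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{remark}
The adversary makes $M^{O(2^D)}$ queries in the WPRF case and $O(32^DM)$ queries in the PRG case. These have the same shape as the domain sizes $\lambda^{2^D}$ and $2^D$ reached in $D$ rounds by the trees of Naor--Reingold~\cite{NR99} and GGM~\cite{GGM86}. Theorem~\ref{thm:linear} escapes the bound because it also uses the map $\phi$. With that map, one round of calls to $W$ is enough.
\end{remark}

\end{document}
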